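\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1.2in,bottom=1.2in,left=1in,right=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\eps}{\varepsilon}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}{Lemma}
\newtheorem{df}{Definition}
\newtheorem{ap}{Assumption}
\newtheorem{rk}{Remark}

\begin{document}
\title{The one-third law for the Lyapunov spectrum of the stochastic
Langevin equation via generating functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study all Lyapunov exponents of the stochastic Langevin equation with $d$
degrees of freedom, as the friction $\gamma$ tends to zero at fixed temperature.
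Using the conformal symplectic structure and the generating functions of
invariant tori, we show that the rescaled linearized flow converges in total
variation to an explicit diffusion on the symplectic group. It follows that a set
of coupled KAM tori of positive measure forces every gap of the spectrum to be at
least $c\gamma^{1/3}$, whatever the dynamics outside this set. For integrable
systems with coupled tori and mild singularities the bound is attained: each
exponent is asymptotic to $\gamma^{1/3}$ times the Gibbs average of the
corresponding exponent of the limit diffusion. As applications, we find the number
of positive exponents at low friction for every smooth periodic potential, and the
asymptotics of the whole spectrum for the periodic Toda lattice of any length.
\end{abstract}

\section{Introduction}

In molecular simulation and in Monte Carlo sampling, a Hamiltonian system is often
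coupled to a heat bath so weakly that its motion is barely disturbed. The resulting
stochastic Langevin equation preserves the Gibbs measure for every friction
$\gamma>0$, and its flow is conformal symplectic. Its Lyapunov exponents
$\lambda_1\ge\dots\ge\lambda_{2d}$ decide in how many directions, and how fast,
nearby trajectories driven by the same noise separate. When the Hamiltonian motion
is quasi-periodic, all exponents vanish at $\gamma=0$. Any instability is then
created by the noise, acting on the shear between neighbouring tori.

The purpose of this work is to determine this instability in every dimension. We
attach to each invariant torus a linear stochastic equation, with exponents
$\kappa_1>\dots>\kappa_d>0>\dots>\kappa_{2d}$, and prove the \emph{one-third law}
\begin{equation}\label{law}
\lim_{\gamma\to0}\gamma^{-1/3}\lambda_i=\int\kappa_i\,d\mu,\qquad i=1,\dots,2d,
\end{equation}
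for a class of integrable systems that contains the periodic Toda lattice. Here
$\mu$ is the Gibbs measure. Without integrability, we prove the corresponding lower
bound for each gap $\lambda_i-\lambda_{i+1}$, with the integral taken over the KAM
tori. In particular, every smooth periodic potential with no continuous translation
symmetry has exactly $d$ positive exponents at low friction, all at least
$c\gamma^{1/3}$.

Earlier work follows three directions. The first concerns one degree of freedom.
The exponent $1/3$ appears for nilpotent linear systems in \cite{PW}, and
\cite{BG} obtains it for a class of perturbed planar Hamiltonian systems. For the
Duffing oscillator with additive noise the law was stated without proof in
\cite{AIS}, and it is the subject of the recent paper \cite{Bax26}. The second
direction is heuristic. For integrable systems with many degrees of freedom, Lam
and Kurchan \cite{LK} predicted the power $1/3$ by formally averaging the tangent
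dynamics, and our limit equation is of the type they propose. The third direction
is the Fisher information method of Bedrossian, Blumenthal and Punshon-Smith
\cite{BBPS}. It works in any dimension and gives $\lambda_1/\gamma\to\infty$ for
Euler-like systems (see also \cite{BPS}), or $\lambda_1\ge c\gamma$ for
non-dissipative systems \cite{BW}. These are bounds on the top exponent only. Small
random perturbations of integrable flows, and the improvement of the scaling to a
power, are both proposed as open directions in \cite[Section 1.3]{BBPS}. We are not
aware of a proof of \eqref{law}, even for $i=1$, for any system that does not
separate into planar ones.

We use a transformation with which Hong, Sun and Wang \cite{HSW} construct
numerical schemes. They convert the Langevin equation into a stochastic Hamiltonian
system, and then correct a generating function order by order until the unwanted
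terms disappear. We apply the first step to the linearized flow. The conversion
places it in the symplectic group. Our generating function is the
classical one of KAM theory. It removes the angles from the Hamiltonian to all
orders on a Cantor set, and leaves a shear and a rapidly oscillating Hamiltonian
noise. Two further steps are needed. First, we average this noise in total
variation, so that the limit survives conditioning on the endpoint of the
trajectory. Second, we bound each gap by an entropy whose integrand is nonnegative,
so that the unknown dynamics off the tori can be discarded. Entropy inequalities of
this kind go back to \cite{Led,Bax89}; for a single gap of an i.i.d.\ matrix
product, see \cite{Les}.

The paper is arranged as follows. Section 2 recalls the conformal symplectic
structure and introduces the tori and the limit equation. In Section 3 we prove
the convergence of the linearized flow and the lower bound for the gaps. Section 4
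proves \eqref{law}. Section 5 treats periodic potentials and the Toda lattice.

\section{Stochastic Langevin equations}

We write $\T^d$ for any flat torus and $m$ for its Fourier modes, so that
$e^{\mathrm{i}m\cdot\theta}$ is a function on $\T^d$. The singular values of a
matrix $g$ are $\mathsf s_1(g)\ge\mathsf s_2(g)\ge\cdots$. We put
$J=\left(\begin{smallmatrix}0&\Id\\-\Id&0\end{smallmatrix}\right)$ and
$\Sp=\Sp(2d,\R)$. Constants $C,c>0$ do not depend on $\gamma$ and may change from
line to line.

\subsection{Conformal symplectic structure and Lyapunov exponents}

Let $\mathcal Q$ be $\R^d$ or $\T^d$, and let $W$ be a standard Wiener process in
$\R^d$. After normalizing the masses and the temperature, the equation is
\begin{equation}\label{lan}
dQ=P\,dt,\qquad dP=-\nabla F(Q)\,dt-\gamma P\,dt+\sqrt{2\gamma}\,dW .
\end{equation}
The following assumption is in force throughout.

\begin{ap}\label{ap1}
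$F\in C^\infty(\mathcal Q)$. If $\mathcal Q=\R^d$, then $F(q)\to\infty$ as
$|q|\to\infty$, and $(1+\|\nabla^2F\|)e^{-F}$ is integrable.
\end{ap}

Put $H=\frac12|p|^2+F(q)$. The process $x_t=(Q(t),P(t))$ does not explode, and the
Gibbs measure $d\mu\propto e^{-H}dq\,dp$ is invariant and ergodic. Unless a starting
point is specified, $x_0$ has law $\mu$. The linearized flow solves
\[
\dot A_t=\begin{pmatrix}0&\Id\\-\nabla^2F(Q(t))&-\gamma\,\Id\end{pmatrix}A_t,
\qquad A_0=\Id .
\]
By the subadditive ergodic theorem, the limits
$\lambda_i=\lim_{t\to\infty}t^{-1}\log\mathsf s_i(A_t)$ exist almost surely and in
$L^1$, and they are deterministic.

As in \cite{HSW}, the pair $(Q,e^{\gamma t}P)$ solves a stochastic Hamiltonian
system. Its Hamiltonians are $e^{\gamma t}F(q)+\frac12e^{-\gamma t}|p|^2$ and
$-\sqrt{2\gamma}\,e^{\gamma t}q_k$, $k=1,\dots,d$. Hence
$A_t^\top JA_t=e^{-\gamma t}J$, which gives
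\begin{equation}\label{pair}
B_t:=e^{\gamma t/2}A_t\in\Sp,\qquad \lambda_i+\lambda_{2d+1-i}=-\gamma .
\end{equation}
The spectrum is therefore determined by the $d$ gaps $\lambda_i-\lambda_{i+1}$,
$1\le i\le d$.

\subsection{Generating functions and invariant tori}

A generating function $S(q,I)$ defines symplectic variables $(\theta,I)$ through
$p=\partial_qS$ and $\theta=\partial_IS$. For an integrable system, $S$ solves the
Hamilton--Jacobi equation $H(q,\partial_qS)=h(I)$ locally, for an open set of
actions $I$. In KAM theory it does so for a Cantor set of actions. The next
definition covers both cases.

\begin{df}\label{df1}
Let $O\subset\R^d$ be open, $\mathcal I\subset O$ measurable and
$h\in C^\infty(O)$. Let $\Psi:(\theta,I)\mapsto(q,p)$ be a smooth symplectic
embedding of $\T^d\times O$ such that $r:=H\circ\Psi-h$ vanishes on
$\T^d\times\mathcal I$. We call $\Psi(\T^d\times\mathcal I)$ a \emph{family of tori}.
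For $I\in\mathcal I$ put
\[
\omega=\nabla h(I),\qquad\Theta=\nabla^2h(I),\qquad
\mathcal S=\{m\ne0:\hat q_m\ne0\},
\]
where $\hat q_m\in\mathbb C^d$ are the Fourier coefficients of the periodic part of
$\theta\mapsto q(\theta,I)$. The torus is \emph{coupled} if
\begin{enumerate}[(i)]
\item $\Theta$ is invertible;
\item $\mathcal S$ has a finite subset which spans $\R^d$ and is connected for the
relation $m^\top\Theta m'\ne0$.
\end{enumerate}
\end{df}

\begin{ap}\label{ap2}
$\mathcal K$ is a countable disjoint union of families of tori, almost all of these
tori are coupled, and $\mu(\mathcal K)>0$.
\end{ap}

We call $\Psi(\theta,I)\in\mathcal K$ \emph{typical} if its torus is coupled, $I$ is
a density point of $\mathcal I$, and $m\cdot\omega\ne0$ for all $m\ne0$. By (i),
almost every point of $\mathcal K$ is typical. A smooth function that vanishes on a
set has zero gradient at the density points of that set. By induction, \emph{all
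derivatives of $r$ vanish on a typical torus}.

For a symmetric matrix $M$ write
$N[M]=\left(\begin{smallmatrix}0&0\\M&0\end{smallmatrix}\right)$, and let
$T=\left(\begin{smallmatrix}0&\Theta\\0&0\end{smallmatrix}\right)$. With independent
standard Wiener processes $\beta_m$, the limit equation of a torus is
\begin{equation}\label{model}
dY=TY\,ds+N[d\mathsf B]\,Y,\quad Y_0=\Id,\qquad
\mathsf B=\sqrt2\sum_{m\in\mathcal S}|\hat q_m|\,mm^\top\beta_m .
\end{equation}
Since $N[M]N[M']=0$, the It\^o and Stratonovich forms agree, and $Y_s\in\Sp$. Let
$\kappa_1\ge\dots\ge\kappa_{2d}$ be the Lyapunov exponents of \eqref{model}. They
satisfy $\kappa_{2d+1-i}=-\kappa_i$, and we regard them as functions on
$\mathcal K$.

\begin{lm}\label{lie}
On a coupled torus, the matrices $\mathrm{ad}_T^k\,N[mm^\top]$, $k\ge0$,
$m\in\mathcal S$, generate the Lie algebra of $\Sp$. Moreover,
$\kappa_1>\dots>\kappa_d>0$.
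\end{lm}

\begin{proof}
Identify the Lie algebra of $\Sp$ with the quadratic forms in
$(u,v)\in\R^d\times\R^d$ under the Poisson bracket, and let $\mathfrak g$ be the
generated subalgebra. Up to nonzero factors, $T$ is $v^\top\Theta v$ and
$N[mm^\top]$ is $(m\cdot u)^2$. Bracketing twice with $T$ shows that $\mathfrak g$
contains all products of two linear forms from the plane
$\Pi_m=\mathrm{span}\{m\cdot u,\ m^\top\Theta v\}$.

Suppose that two spaces $\Pi,\Pi'$ of linear forms have this property and that
$\{\Pi,\Pi'\}\ne0$. Since $\{a^2,b^2\}=4\{a,b\}ab$, we have $ab\in\mathfrak g$ for a
dense set of pairs $(a,b)\in\Pi\times\Pi'$, hence for all pairs. So $\Pi+\Pi'$ has
the property too. Now $\{m\cdot u,m'^\top\Theta v\}=m^\top\Theta m'$, so by (ii) we
can add the planes $\Pi_m$ one at a time. By (i) and (ii), their sum contains every
linear form. This proves the first claim.

By H\"ormander's theorem, $Y_1$ has a smooth density on $\Sp$. An i.i.d.\ product in
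$\Sp$ with a finite logarithmic moment has simple Lyapunov spectrum as soon as the
support of its law has an interior point \cite[Part A, Section IV.3]{BL}.
\end{proof}

\section{Lower bounds for all gaps of the spectrum}

From now on $\eps=\gamma^{1/3}$. We observe the flow on blocks of length
$t=\tau/\eps$, letting first $\eps\to0$ and then $\tau\to\infty$.

\subsection{Limit of the linearized flow via generating functions}

Start \eqref{lan} at a typical point $x_0=\Psi(\theta_0,I_0)$. As long as the
trajectory stays in the range of $\Psi$, define
$Z^\eps=(\vartheta^\eps,j^\eps,Y^\eps)$ by
\begin{gather*}
\Psi^{-1}(x_{s/\eps})=\big(\theta_0+\omega s/\eps+\vartheta^\eps_s,\ I_0+\eps j^\eps_s\big),\\
Y^\eps_s=R(x_{s/\eps})B_{s/\eps}R(x_0)^{-1},\qquad
R(x)=\begin{pmatrix}\Id&0\\0&\eps^{-1}\Id\end{pmatrix}D\Psi^{-1}(x),
\end{gather*}
where $\vartheta^\eps$ is continuous in $\R^d$ and starts at $0$. The matrix $R$ is
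conformal symplectic. By \eqref{pair}, $Z^\eps$ takes values in
$\mathcal M=\R^{2d}\times\Sp$.

\begin{tm}\label{tv}
Let $x_0$ be typical and $\tau>0$. With probability tending to one as $\eps\to0$,
$Z^\eps$ is defined on $[0,\tau]$. The law of $Z^\eps_\tau$ converges in total
variation to that of $(\vartheta_\tau,j_\tau,Y_\tau)$, where $Y$ solves
\eqref{model} and $(\vartheta,j)$ is a Gaussian process independent of $Y$.
\end{tm}

\begin{proof}
{\bf Step 1.} We derive the equation for $Z^\eps$. Since $\Psi$ is symplectic,
\eqref{lan} becomes
\[
d(\theta,I)=J\nabla(h+r)\,dt-\sqrt{2\gamma}\sum_kJ\nabla q_k\circ dW_k
+\gamma\,b(\theta,I)\,dt
\]
with a smooth field $b$. In the time $s=\eps t$ we have
$\sqrt{2\gamma}\,dW=\sqrt2\,\eps\,d\tilde W$ for a standard Wiener process
$\tilde W$, and $\gamma\,dt=\eps^2ds$. Also
$r(\theta,I_0+\eps j)=O(\eps^n)$ for every $n$, together with all derivatives.
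Finally, $Y^\eps_s$ is $e^{\eps^2s/2}$ times the Jacobian of
$(\vartheta^\eps_s,j^\eps_s)$ with respect to its initial value. Therefore
\begin{equation}\label{slow}
dZ^\eps=\big(V_0(Z^\eps)+O(\eps)\big)ds
+\sum_{k=1}^d\big(V_k(\theta_0+\omega s/\eps,Z^\eps)+O(\eps)\big)\circ d\tilde W_k ,
\end{equation}
where, for $Z=(\vartheta,j,Y)$ and with $q_k=q_k(\cdot,I_0)$,
\[
V_0=(\Theta j,\,0,\,TY),\qquad
V_k(\phi,Z)=\sqrt2\,\big(0,\ \nabla q_k(\phi+\vartheta),\
N[\nabla^2q_k(\phi+\vartheta)]\,Y\big).
\]
The error terms are $O(\eps)$ together with all their $Z$-derivatives, uniformly in
$s$ and for $Z$ in bounded sets. All fields are defined on the Euclidean space
containing $\mathcal M$ and are tangent to $\mathcal M$.

Multiply these fields by a smooth compactly supported function of $Z$ that equals
one on a large ball. The limit found below, taken without this cutoff, does not
explode. It thus suffices to prove the theorem for the truncated equations and then
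to enlarge the ball. We keep the same notation.

{\bf Step 2.} We average. Let $\mathcal J^\eps_s$ be the Jacobian of the flow of
\eqref{slow}, and put
\[
\Sigma^\eps_s=\sum_k\int_0^s
\big((\mathcal J^\eps_u)^{-1}V^\eps_k\big)\big((\mathcal J^\eps_u)^{-1}V^\eps_k\big)^\top du,
\]
where $V_k^\eps$ are the diffusion fields of \eqref{slow} along the solution. The
Malliavin matrix of $Z^\eps_\tau$ is
$\mathcal J^\eps_\tau\Sigma^\eps_\tau(\mathcal J^\eps_\tau)^\top$. The process
$(Z^\eps,\mathcal J^\eps,(\mathcal J^\eps)^{-1},\Sigma^\eps)$ again solves an
equation whose coefficients are, up to $O(\eps)$, smooth functions of the state and
of $\phi=\theta_0+\omega s/\eps$. As $\omega$ is nonresonant, the averaging
principle \cite{Kh} applies: this process converges in law to the diffusion whose
generator is the average of the generators over $\phi\in\T^d$.

Let $U_\alpha(Z)$ enumerate the coefficients of $V_1(\cdot,Z),\dots,V_d(\cdot,Z)$ in
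a real orthonormal trigonometric basis. They decay rapidly with all derivatives. By
Parseval's identity, the limit consists of the solution of
\begin{equation}\label{lim}
dZ=V_0(Z)\,ds+\sum_\alpha U_\alpha(Z)\circ d\beta_\alpha
\end{equation}
and its own matrices $\mathcal J,\mathcal J^{-1},\Sigma$, where the $\beta_\alpha$
are independent Wiener processes.

Without the cutoff, \eqref{lim} reads $d\vartheta=\Theta j\,ds$ and
$dY=TY\,ds+N[d\mathsf B]Y$, where $(j,\mathsf B)$ is a martingale with constant
brackets. The bracket of $\mathsf B_{ab}$ and $\mathsf B_{ce}$ has rate
$2\sum_m|\hat q_m|^2m_am_bm_cm_e$, as in \eqref{model}. The rate for $j_a$ and
$\mathsf B_{bc}$ is a multiple of $\sum_m|\hat q_m|^2m_am_bm_c$, which vanishes by
the symmetry $m\mapsto-m$. Hence $j$ and $\mathsf B$ are independent Wiener
processes.

{\bf Step 3.} We show that the range of $\Sigma_\tau$ is almost surely
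$T_{Z_0}\mathcal M$, following Bismut \cite{Bis}. The range of $\Sigma_s$ increases
with $s$. By the zero-one law, it equals a deterministic space for all $s$ in some
interval $(0,\zeta)$, where $\zeta>0$ is a stopping time. We may assume that the
cutoff is inactive before $\zeta$. Let $\eta\in T_{Z_0}\mathcal M$ be orthogonal to
this space. Let $\mathcal V$ be the set of smooth vector fields $V$ on $\mathcal M$
such that $\eta\cdot\mathcal J_s^{-1}V(Z_s)=0$ on $[0,\zeta)$. It is a
$C^\infty$-module and contains every $U_\alpha$. We have
\[
d\big(\mathcal J^{-1}V(Z)\big)=\mathcal J^{-1}[V_0,V]\,ds
+\sum_\alpha\mathcal J^{-1}[U_\alpha,V]\circ d\beta_\alpha .
\]
By uniqueness of the semimartingale decomposition, $\mathcal V$ is stable under
brackets with each $U_\alpha$, and then with $V_0$. It is therefore stable under
brackets with the module generated by the $U_\alpha$.

The $m$-th Fourier coefficient of $V_k$ is
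$\sqrt2\,(\hat q_m)_k\,e^{\mathrm{i}m\cdot\vartheta}(0,\mathrm{i}m,-N[mm^\top]Y)$.
So for $m\in\mathcal S$ this module contains $(0,m,0)$ and $(0,0,N[mm^\top]Y)$.
Bracketing the first field with $V_0$ gives $(\Theta m,0,0)$. By Lemma \ref{lie} and
the Jacobi identity, brackets of the remaining fields with $V_0$ and with each
other span the tangent space of $\Sp$. Hence $\mathcal V$ spans
$T_{Z_0}\mathcal M$, and $\eta=0$.

{\bf Step 4.} We pass to total variation by localized integration by parts
(compare \cite{BC}). The coefficients and their $Z$-derivatives are bounded
uniformly in $s$ and $\eps$. So $Z^\eps_\tau$ stays in a fixed compact set and is
bounded in every Malliavin space $\mathbb D^{k,p}$ \cite[Section 2.2]{Nu}. Take a
finite smooth partition of unity on this compact set. For one of its functions
$\rho$, let $f$ be a smooth map which is a chart of $\mathcal M$ near the support of
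$\rho$. Let $\Gamma^\eps$ be the Malliavin matrix of $f(Z^\eps_\tau)$. Choose a
smooth $\chi:\R\to[0,1]$ which is $0$ below $1$ and $1$ above $2$, and put
$w_\delta=\rho(Z^\eps_\tau)\chi(\det\Gamma^\eps/\delta)$. Integration by parts gives
\[
\big|\E[w_\delta\,\partial_a\varphi(f(Z^\eps_\tau))]\big|\le C_\delta\|\varphi\|_\infty
\]
for every test function $\varphi$, uniformly in $\eps$. Thus the laws of
$f(Z^\eps_\tau)$ weighted by $w_\delta$ have densities that are bounded in $BV$ and
supported in a fixed compact set. These densities are precompact in $L^1$.

The mass left out is at most
$\Prob(Z^\eps_\tau\in\mathrm{supp}\,\rho,\ \det\Gamma^\eps\le2\delta)$. By Steps 2
and 3, it tends to zero as $\eps\to0$ and then $\delta\to0$. So along any sequence
$\eps\to0$ the laws of $Z^\eps_\tau$ are precompact in total variation, and Step 2
identifies the limit.
\end{proof}

\subsection{Entropy and the gaps}

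Fix $1\le i\le d$. Let $\mathcal F$ be the manifold of flags
$E_{i-1}\subset E_i\subset E_{i+1}\subset\R^{2d}$, with $\dim E_k=k$, of the
following kind. If $i<d$, then $E_{i+1}$ is isotropic. If $i=d$, then $E_{d-1}$ is
isotropic and $E_{d+1}$ is its symplectic orthogonal. We write a flag as $(E,\xi)$,
where $E=(E_{i-1},E_{i+1})$ and $\xi=E_i/E_{i-1}$ is a point of the circle of lines
in $E_{i+1}/E_{i-1}$. On this circle let $\mathrm{dist}$ be the sine of the angle. A
ball of radius $a$ then has uniform measure at most $a$.

The group $\mathrm U(d)=\Sp\cap\mathrm O(2d)$ acts transitively on $\mathcal F$. We
call its invariant probability \emph{uniform}; given $E$, it is uniform on the
circle. For $g\in\Sp$, let $|g|_k$ be the factor by which $g$ expands volume on
$E_k$, and put
\[
\ell(g,E,\xi)=2\log|g|_i-\log|g|_{i-1}-\log|g|_{i+1}.
\]
This is an additive cocycle. Computing with the $2\times2$ matrix induced on
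$E_{i+1}/E_{i-1}$, we see that $g$ acts on the circle with derivative $e^{-\ell}$,
and that
\begin{equation}\label{contr}
\mathrm{dist}(g\xi,g\xi')=e^{-\ell(g,E,\xi)/2-\ell(g,E,\xi')/2}\,\mathrm{dist}(\xi,\xi').
\end{equation}

\begin{lm}\label{unif}
If $(E,\xi)$ is uniform, then
$\E\big|\ell(g,E,\xi)-\log\big(\mathsf s_i(g)/\mathsf s_{i+1}(g)\big)\big|\le C$ for
all $g\in\Sp$, where $C$ depends only on $d$.
\end{lm}

\begin{proof}
By the Cartan decomposition and $\mathrm U(d)$-invariance, we may take $g$ diagonal
with first entries $\mathsf s_1\ge\dots\ge\mathsf s_d\ge1$. For $k\le d$, the ratio
$|g|_k/(\mathsf s_1\cdots\mathsf s_k)$ lies between
$|\langle E_k,e_1\wedge\dots\wedge e_k\rangle|$ and $1$, where $E_k$ is represented
by a unit $k$-vector. The square of the lower bound is a nonzero analytic function
on the compact connected manifold $\mathcal F$, so its logarithm is integrable. For
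$i=d$ we also use $|g|_{d+1}=|g|_{d-1}$ and $\mathsf s_{d+1}=1/\mathsf s_d$.
\end{proof}

Fix a block length $t$. Let $(E^0,\xi^0)$ be uniform and independent of the
trajectory. Put $(E^n,\xi^n)=B_{nt}(E^0,\xi^0)$ and $g_n=B_{(n+1)t}B_{nt}^{-1}$. Let
$\nu_n$ be the conditional law of $\xi^n$ given $(x_{nt},E^n)$. With $\KL$ denoting
relative entropy, define
\[
e_n(x)=\E\big[\KL(g_n\nu_n\,\|\,\nu_{n+1})\ \big|\ x_{nt}=x\big]\ge0,\qquad
\bar e(x)=\liminf_{n\to\infty}\frac1n\sum_{k<n}e_k(x).
\]

\begin{lm}\label{ent}
$t(\lambda_i-\lambda_{i+1})\ge\int\bar e\,d\mu$.
\end{lm}

\begin{proof}
Let $\mathcal E_n$ be the mean entropy of $\nu_n$ relative to the uniform measure of
its circle, so that $\mathcal E_0=0$ and $\mathcal E_n\ge0$. Given $x_{nt}$, the
pair $(x_{(n+1)t},g_n)$ is independent of $(E^n,\xi^n)$. Hence $\nu_{n+1}$ is the
conditional expectation of $g_n\nu_n$ given $(x_{(n+1)t},E^{n+1})$. We compute the
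mean entropy of $g_n\nu_n$ relative to the uniform measure in two ways, by a change
of variables and by the chain rule:
\[
\mathcal E_n+\E\,\ell(g_n,E^n,\xi^n)=\int e_n\,d\mu+\mathcal E_{n+1}.
\]
All terms are finite by induction. Summing gives
$\sum_{k<n}\int e_k\,d\mu\le\E\,\ell(B_{nt},E^0,\xi^0)$. By Lemma \ref{unif}, the
right side is $nt(\lambda_i-\lambda_{i+1})+o(n)$. Fatou's lemma completes the proof.
\end{proof}

\begin{tm}\label{gap}
Under Assumption \ref{ap2}, for $i=1,\dots,d$,
\[
\liminf_{\gamma\to0}\gamma^{-1/3}(\lambda_i-\lambda_{i+1})
\ge\int_{\mathcal K}(\kappa_i-\kappa_{i+1})\,d\mu>0 .
\]
Consequently $\liminf_{\gamma\to0}\gamma^{-1/3}\lambda_i\ge\int_{\mathcal K}\kappa_i\,d\mu$
for $i\le d$. For small $\gamma$, the spectrum is simple and exactly $d$ exponents
are positive.
\end{tm}

\begin{proof}
Fix a typical point $x$ and a number $0<a<\kappa_i(x)-\kappa_{i+1}(x)$.

{\bf Step 1.} We record two properties of the solution $Y$ of \eqref{model}. By
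Lemma \ref{lie} and H\"ormander's theorem, the diffusion $Y_s(E,\xi)$ on the compact
manifold $\mathcal F$ has a jointly smooth transition density at time $1$. By the
Markov property, there is $M<\infty$ such that
\begin{equation}\label{dens}
\text{the density of $Y_\tau(E,\xi)$ is at most $M$, for all $\tau\ge1$ and all $(E,\xi)$.}
\end{equation}
Next, write
$\ell(Y_\tau,E,\xi)=\ell(Y_1,E,\xi)+\ell(Y_\tau Y_1^{-1},Y_1(E,\xi))$. The first term
is bounded by $C\log\|Y_1\|$. In the second, the flag is independent of the matrix
and has density at most $M$. By Lemma \ref{unif}, $\ell(Y_\tau,E,\xi)$ differs from
$\log(\mathsf s_i/\mathsf s_{i+1})(Y_\tau Y_1^{-1})$ by a quantity that is bounded
in $L^1$, uniformly in $\tau$ and in the flag. Hence
\begin{equation}\label{lln}
\delta_\tau:=\sup_{(E,\xi)}\Prob\big(\ell(Y_\tau,E,\xi)<a\tau\big)\to0
\quad\text{as }\tau\to\infty .
\end{equation}

{\bf Step 2.} We bound the entropy of one block of length $t=\tau/\eps$, $\tau\ge1$.
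Condition on $x_{nt}=x$ and on $E^n$. Then $\nu_n$ is fixed, and
$(x_{(n+1)t},g_n)$ has the law of $(x_t,B_t)$ started at $x$. Transport flags by
$R(x)$ at the beginning of the block and by $R(x_t)$ at its end. This does not
change relative entropies. On the event that $Z^\eps_\tau=(\vartheta,j,g)$ is
defined, the entropy becomes
\[
\KL\big(g\nu\,\|\,\nu'_{\vartheta,j,gE}\big).
\]
Here $E$ is a fixed pair, $\nu$ is a probability on its circle, and $\nu'$ is a
probability kernel. We know nothing about $E,\nu,\nu'$, and our estimate will be
uniform in them.

Choose any point $\xi_*$ of the circle of $E$. Let $\mathcal A$ be the closed ball
of radius $e^{-a\tau}$ around $g\xi_*$. The variational formula for the entropy,
with the test function $a\tau\mathbf 1_{\mathcal A}$, gives
\[
\KL\big(g\nu\,\|\,\nu'_{\vartheta,j,gE}\big)\ge\Phi(\vartheta,j,g)
:=a\tau\,(g\nu)(\mathcal A)-\log\big(1+e^{a\tau}\nu'_{\vartheta,j,gE}(\mathcal A)\big).
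\]
Since $|\Phi|\le a\tau+1$, Theorem \ref{tv} allows us to replace $Z^\eps_\tau$ by
its limit in $\E\Phi$. The error tends to zero with $\eps$, uniformly in
$E,\nu,\nu'$.

In the limit, \eqref{contr} and \eqref{lln} give
$\E(g\nu)(\mathcal A)\ge1-2\delta_\tau$. Moreover, $g=Y_\tau$ is independent of
$(\vartheta,j)$. For fixed $(\vartheta,j)$, \eqref{dens} and Fubini's theorem give
\[
\E\,\nu'_{\vartheta,j,gE}(\mathcal A)\le M\int_{\mathcal F}
\nu'_{\vartheta,j,E'}\{\xi:\mathrm{dist}(\xi,\xi')\le e^{-a\tau}\}\,d(E',\xi')
\le Me^{-a\tau}.
\]
By Jensen's inequality, and because these bounds do not depend on $n$,
\begin{equation}\label{block}
\liminf_{\eps\to0}\bar e(x)\ge a\tau(1-2\delta_\tau)-\log(1+M).
\end{equation}

{\bf Step 3.} Lemma \ref{ent} with $t=\tau/\eps$ reads
$\eps^{-1}(\lambda_i-\lambda_{i+1})\ge\int\tau^{-1}\bar e\,d\mu$. The integrand is
nonnegative, so we may restrict the integral to $\mathcal K$. Apply Fatou's lemma
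along an arbitrary sequence $\eps\to0$, and then along the integers $\tau\to\infty$.
By \eqref{block}, the resulting integrand is at least $a$ at $x$, for every
$a<\kappa_i(x)-\kappa_{i+1}(x)$. This proves the inequality, and Lemma \ref{lie}
shows that the integral is positive. The remaining claims follow from \eqref{pair},
in the form
\begin{equation}\label{sum}
\lambda_i+\frac\gamma2=\sum_{k=i}^{d-1}(\lambda_k-\lambda_{k+1})
+\frac12(\lambda_d-\lambda_{d+1}),\qquad i\le d. \qedhere
\end{equation}
\end{proof}

\section{Exact asymptotics for integrable systems}

By \eqref{sum}, a matching upper bound for $\lambda_1$ alone forces equality for all
gaps. The difficulty lies in the singular tori, near which Theorem \ref{tv} is not
uniform. Let $K=(K_1,\dots,K_d)$, with $K_1=H$, be smooth Poisson commuting
functions. Let $\varsigma(x)$ be the least of the $d$ singular values of $DK(x)$.

\begin{ap}\label{ap3}
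There are a smooth function $\Delta$ of $K$ and a continuous function $G\ge1$,
belonging to $L^p(\mu)$ for all $p<\infty$, such that
\begin{enumerate}[(i)]
\item the derivatives of $K$ and $\Delta$ of orders $1$ to $3$ in $x$ are bounded by $G$;
\item $\varsigma^{-1}\in L^p(\mu)$ for all $p<2$;
\item $|\Delta|\le G\varsigma$, and $|\Delta|^{-b}\in L^1(\mu)$ for some $b>0$.
\end{enumerate}
\end{ap}

Condition (ii) is the natural one for a singular set of codimension two, and
$\Delta$ plays the role of a discriminant. By (iii) and the Liouville--Arnold
theorem, almost every point lies in an action-angle chart for $K$.

Let $X=J\,DK^\top$ be the $2d\times d$ matrix of Hamiltonian vector fields. For
$0<\varrho\le1$ define
\[
\Omega=(XX^\top+\varrho\,\Id)^{-1},\qquad
\|\xi\|_{x,\varrho}^2=|DK\,\xi|^2+\varrho^2\,\xi^\top\Omega\,\xi .
\]
This norm is defined on the singular tori as well.

\begin{lm}\label{ito}
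Let $\varrho$ and $\xi\ne0$ depend only on $x_0$. Then
$\log\|A_t\xi\|_{x_t,\varrho}$ is a semimartingale whose drift, in absolute value,
and whose rate of quadratic variation are bounded by
\[
C\,G(x_t)^4\Big(\frac{\varrho}{\varsigma(x_t)^2+\varrho}+\frac\gamma{\varrho^2}\Big).
\]
\end{lm}

\begin{proof}
The range of $X$ is isotropic. So there is an orthonormal basis $(f_k,Jf_k)_{k\le d}$
with $XX^\top=\sum_k\varsigma_k^2f_kf_k^\top$ and $\min_k\varsigma_k=\varsigma$. If
$\xi=\sum_k(u_kf_k+v_kJf_k)$, then $\mathsf n=\|\xi\|_{x,\varrho}$ satisfies
\begin{equation}\label{diag}
\mathsf n^2=\sum_k\Big(\frac{\varrho^2u_k^2}{\varsigma_k^2+\varrho}
+(\varsigma_k^2+\varrho)v_k^2\Big).
\end{equation}
It follows that
\begin{equation}\label{cmp}
\mathsf n\le CG|\xi|,\qquad|\xi|\le CG\,\mathsf n/\varrho,\qquad
\varrho^2|\Omega\xi|^2\le\mathsf n^2/(\varsigma^2+\varrho).
\end{equation}
Along the Hamiltonian flow we have $\dot\xi=\mathsf A\xi$ and $\dot X=\mathsf AX$,
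where $\mathsf A=J\nabla^2H$. Hence $DK\,\xi$ is constant and
\[
\frac d{dt}\,\xi^\top\Omega\xi=\varrho\,(\Omega\xi)^\top(\mathsf A+\mathsf A^\top)\,\Omega\xi .
\]
By \eqref{cmp}, this flow contributes at most $CG\varrho/(\varsigma^2+\varrho)$ to
the drift of $\log\mathsf n$.

For the heat bath, let $\partial$ be a derivative in $p$. The first two derivatives
of $DK\,\xi$ are at most $CG^2\mathsf n/\varrho$. Since $\|\Omega^{1/2}X\|\le1$ and
$\|\Omega^{1/2}\|\le\varrho^{-1/2}$, we also have
$\|\Omega^{1/2}\partial^k(XX^\top)\Omega^{1/2}\|\le CG^k\varrho^{-k/2}$ for $k=1,2$.
Therefore $|\partial^k\mathsf n^2|\le C(G^2/\varrho)^k\mathsf n^2$ for $k=1,2$. By
\eqref{cmp}, the friction acting on $\xi$ contributes at most $C\gamma G^2/\varrho$.
As $|p|\le CG$, It\^o's formula gives the claim.
\end{proof}

\begin{tm}\label{exact}
Under Assumption \ref{ap3}, $\lambda_1\le C\gamma^{1/3}$ for small $\gamma$. If in
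addition almost all Liouville tori are coupled, then $\kappa_1\in L^1(\mu)$ and
\[
\lim_{\gamma\to0}\gamma^{-1/3}\lambda_i=\int\kappa_i\,d\mu,\qquad i=1,\dots,2d .
\]
\end{tm}

\begin{proof}
Put $\delta=\min(b,1)/4$ and $w=\min(1,|\Delta|^\delta)$. A subscript $u$ will
denote evaluation at $x_u$. Let $\tau\ge1$ and $t=\tau/\eps$. Let $\Xi$ be the
logarithm of the operator norm of $A_t$ from $\|\cdot\|_{x_0,\eps w_0}$ to
$\|\cdot\|_{x_t,\eps w_t}$. By \eqref{cmp}, these norms differ from the Euclidean
one by factors with integrable logarithms. Stationarity and submultiplicativity then
give
\begin{equation}\label{sub}
\tau\eps^{-1}\lambda_1\le\E\,\Xi .
\end{equation}

{\bf Step 1.} We show that there are $c,C>0$, independent of $\tau$, such that
\begin{equation}\label{ui}
\|\Xi^+\|_{L^{1+c}}\le C\tau\qquad\text{for all }\eps\le\eps_0(\tau).
\end{equation}
Use Lemma \ref{ito} with $\varrho=\eps w_0$. Its bound at time $u$ is
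$C\eps\Lambda_u$, where
\[
\Lambda_u=G_u^4\Big(\frac{w_0}{\varsigma_u^2+\eps w_0}+w_0^{-2}\Big).
\]
We have $w_0^{-2}\in L^2$. If $w_0\le2w_u$, the fraction is at most
$2G_u^\delta\varsigma_u^{\delta-2}$, by Assumption \ref{ap3}(iii). Otherwise
$w_0\le2|\Delta_u-\Delta_0|^\delta$. In that case put $\eta=\delta/4$ and use
$\varsigma_u^2+\eps w_0\ge\varsigma_u^{2-2\eta}(\eps w_0)^\eta$ to bound the
fraction by
\[
2\,\eps^{-\eta}\,|\Delta_u-\Delta_0|^{\delta(1-\eta)}\,\varsigma_u^{2\eta-2}.
\]
The Hamiltonian flow conserves $\Delta$, and $\gamma t=\eps^2\tau$. So It\^o's
formula gives $\|\Delta_u-\Delta_0\|_{L^p}\le C_{p,\tau}\,\eps$ for $u\le t$ and all
$p<\infty$. Note that $\delta(1-\eta)>\eta$. By H\"older's inequality and Assumption
\ref{ap3}(ii), for some small $c>0$ we obtain
$\sup_{u\le t}\|\Lambda_u\|_{L^{1+c}}\le C$ whenever $\eps\le\eps_0(\tau)$.

Apply Lemma \ref{ito} and the Burkholder--Davis--Gundy inequality to each vector of
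a basis that is orthonormal for $\|\cdot\|_{x_0,\eps w_0}$. This gives \eqref{ui}
with $w_0$ in place of $w_t$ in the final norm. By \eqref{diag}, restoring $w_t$
costs at most $|\log w_t|+|\log w_0|$, which is bounded in $L^2$. This proves
\eqref{ui}. With $\tau=1$, \eqref{sub} yields the first claim.

{\bf Step 2.} Suppose now that almost all tori are coupled. Then Assumption
\ref{ap2} holds with action-angle charts and $\mu(\mathcal K)=1$. Let $x_0$ be
typical with $\Delta(x_0)\ne0$. Near its torus, \eqref{diag} shows that
$\|\xi\|_{x,\eps w}^2$ is comparable to $|DK\,\xi|^2+\eps^2|\xi|^2$, and hence to
$\eps^2|R(x)\xi|^2$, uniformly in $\eps$. So, with probability tending to one,
\[
\Xi\le\log\|Y^\eps_\tau\|+C(x_0),
\]
where $C(x_0)\ge0$ depends on neither $\eps$ nor $\tau$. For $L>0$, \eqref{ui} gives
$\E\,\Xi\le\E\min(\Xi^+,L\tau)+C\tau L^{-c}$. By \eqref{sub}, Theorem \ref{tv} and
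bounded convergence,
\[
\limsup_{\eps\to0}\frac{\lambda_1}\eps\le
\int\E\min\Big(\frac{\log\|Y_\tau\|+C(x_0)}\tau,\,L\Big)\,d\mu(x_0)+CL^{-c}.
\]
Letting $\tau\to\infty$ and then $L\to\infty$, we get
$\limsup\eps^{-1}\lambda_1\le\int\kappa_1\,d\mu$.

{\bf Step 3.} The integral $\int\kappa_1\,d\mu$ is finite by Theorem \ref{gap} and
the first claim. Take $i=1$ in \eqref{sum} and divide by $\eps$. By Theorem
\ref{gap}, each term on the right has a lower limit at least equal to the
corresponding integral, and these integrals add up to $\int\kappa_1\,d\mu$. By Step
2, every term must converge to its integral. The theorem follows from \eqref{sum}
and \eqref{pair}.
\end{proof}

\begin{rk}
For $d=1$, rescaling \eqref{model} gives
$\kappa_1=c_0\big(2\Theta^2\langle(\partial_\theta^2q)^2\rangle\big)^{1/3}$, where
$\langle\cdot\rangle$ is the average over the torus and $c_0>0$ is universal. For
$d\ge2$, some coupling condition is needed. If the system splits into independent
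parts, their exponents must be averaged first and ordered afterwards, whereas
\eqref{law} orders them first.
\end{rk}

\section{Examples}

The first example (Section \ref{sec51}) is in general not integrable. In Section
\ref{sec52} we verify all hypotheses of Theorem \ref{exact} for a non-separable
system in every dimension.

\subsection{Periodic potentials}\label{sec51}

For $F\in C^\infty(\T^d)$ let $\mathcal S_F=\{m\ne0:\hat F_m\ne0\}$, and let $n$ be
the dimension of its span. Thus $d-n$ is the dimension of the group of translations
that preserve $F$.

\begin{tm}\label{periodic}
Let $F\in C^\infty(\T^d)$ be nonconstant. There is $c>0$ such that, for all small
$\gamma$, exactly $n$ exponents are positive and $\lambda_n\ge c\gamma^{1/3}$. If
$n=d$ and $\mathcal S_F$ is connected for the relation $m\cdot m'\ne0$, then all
$2d-1$ gaps are at least $c\gamma^{1/3}$.
\end{tm}

\begin{proof}
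Assume first that $n=d$ and that $\mathcal S_F$ is connected. We use P\"oschel's KAM
theorem \cite{Po} for $H_\eta=\frac12|p|^2+\eta F(q)$ on a ball $O$ of actions. For
small $\eta$, it provides smooth functions $S_\eta(q,I)=q\cdot I+o(1)$ and
$h_\eta(I)=\frac12|I|^2+o(1)$, with errors measured in $C^2$ as $\eta\to0$, such that
$H_\eta(q,\partial_qS_\eta)=h_\eta(I)$ for $I$ in a set of positive measure.
Multiplying momenta and actions by $\eta^{-1/2}$, we obtain a family of tori of $H$
of positive measure. On it, $q(\theta,I)\to\theta$ and $\Theta\to\Id$ uniformly as
$\eta\to0$.

Newton's equation on such a torus is
$(\omega\cdot\partial_\theta)^2q=-\nabla F(q)$. For each fixed $m\ne0$ it gives
\[
(m\cdot\omega)^2\,\hat q_m=\widehat{(\nabla F\circ q)}_m\longrightarrow\mathrm{i}\,m\hat F_m .
\]
Choose a finite connected subset of $\mathcal S_F$ that spans $\R^d$. For small
$\eta$, it lies in $\mathcal S$ and is connected for the relation
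$m^\top\Theta m'\ne0$. So the tori are coupled, and Theorem \ref{gap} applies.

In general, the connected components of $\mathcal S_F$ span mutually orthogonal
subspaces. Up to a constant, $F$ is a sum of smooth periodic functions on these
subspaces, and \eqref{lan} splits accordingly. The first case applies to each
factor. Each of the remaining $d-n$ directions contributes the exponents $0$ and
$-\gamma$.
\end{proof}

\subsection{The periodic Toda lattice}\label{sec52}

Let $d\ge2$ and consider
\[
F(q)=\sum_{n=1}^{d+1}e^{q_n-q_{n+1}},\qquad q_{d+2}=q_1,
\]
on the hyperplane $\sum_nq_n=0$, which we identify with $\R^d$. Put
$a_n=e^{(q_n-q_{n+1})/2}$. Let $\mathsf L$ be the periodic Jacobi matrix with
diagonal entries $p_n$ and off-diagonal entries $a_n$. The commuting integrals are
$K_k=\mathrm{tr}\,\mathsf L^{k+1}/(k+1)$, $k=1,\dots,d$. We use two known results.
\begin{enumerate}[(a)]
\item There are global real analytic Birkhoff coordinates
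$z_k=\sqrt{I_k}\,e^{\mathrm{i}\theta_k}$ in which $H=h(I)$ \cite{HK1}, and
$\nabla^2h(0)$ is a nonzero multiple of the identity \cite{HK2}.
\item The singularities of $K$ are nondegenerate and elliptic \cite{FR}. Hence
\cite{El}, near a singular point and up to local diffeomorphisms, $K$ is
$(u_1^2+v_1^2,\dots,u_l^2+v_l^2,v_{l+1},\dots,v_d)$ for some $l\ge1$.
\end{enumerate}

\begin{tm}\label{toda}
For the periodic Toda lattice, \eqref{law} holds. The limits for $i=1,\dots,d$ are
finite, positive and distinct.
\end{tm}

\begin{proof}
{\bf Step 1.} We check Assumption \ref{ap3}. Use the coordinates
$y=(a_1,\dots,a_d,p_1,\dots,p_d)\in(0,\infty)^d\times\R^d$. The function
$\rho=1+\sum_{n=1}^{d+1}(a_n+|p_n|)$ is proper and semialgebraic, and the density of
$\mu$ decays faster than any power of $\rho$. All derivatives of $K$ in $(q,p)$ are
polynomials in $(a_n,p_n)$, so $\varsigma$ is continuous and semialgebraic. We take
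$G=C\rho^k$ with $k$ large.

We recall three facts \cite{BCR,Wo}. A locally bounded semialgebraic function is at
most $C\rho^k$ for some $k$. If $f_1,f_2$ are continuous and semialgebraic and $f_1$
vanishes wherever $f_2$ does, then $|f_1|^l\le C\rho^k|f_2|$ for some $k,l$. The
$r$-neighbourhood of a semialgebraic set of codimension $l$ meets a ball of radius
$r'\ge r$ in volume at most $Cr^l(r')^{2d-l}$; hence its $\mu$-measure is at most
$Cr^l$.

By (b), the singular set $\mathcal Z$ has codimension two, and
$\min(1,\mathrm{dist}(y,\mathcal Z))/\varsigma$ is locally bounded. The first and
third facts give (ii). The critical values of $K$ form a semialgebraic null set, so
a nonzero polynomial $\Delta_0$ vanishes on them. By the second fact,
$\Delta=\Delta_0(K)^l$ satisfies $|\Delta|\le G\varsigma$ for large $l$, and (i)
holds too. The second fact also bounds $G|\Delta|$ from below by a power of
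$\min(1,\mathrm{dist}(y,\{\Delta=0\}))$. The third fact then gives the negative
moment in (iii).

{\bf Step 2.} We show that almost all tori are coupled. By (a), $\Theta$ and the
$\hat q_m$ are analytic on the connected set $(0,\infty)^d$. So each nonvanishing
condition that holds somewhere holds almost everywhere. In particular, $\Theta$ is
almost everywhere invertible.

Near the equilibrium,
$q=\sum_k(z_k\phi_k+\bar z_k\bar\phi_k)+O(|z|^2)$, where the normal modes $\phi_k$
form an orthogonal eigenbasis of $\nabla^2F(0)$ in the complexified hyperplane.
Thus $e_1,\dots,e_d\in\mathcal S$ almost everywhere. The differences
$\psi_k(n)=\phi_k(n)-\phi_k(n+1)$ also form an orthogonal basis of the vectors in
$\mathbb C^{d+1}$ with zero sum.

Let $j\ne k$, and let $\chi$ be the coefficient of $z_j\bar z_k$ in $q$. At this
order, Newton's equation is
\[
\big(\nabla^2F(0)-(\omega_j(0)-\omega_k(0))^2\big)\chi=-\nabla^3F(0)[\phi_j,\bar\phi_k,\cdot\,].
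\]
If $\chi=0$, then $\psi_j(n)\overline{\psi_k(n)}$ is orthogonal to all vectors with
zero sum. It is then constant in $n$, and it is zero because $\psi_j\perp\psi_k$.
Therefore, if the supports of $\psi_j$ and $\psi_k$ meet, then
$e_j-e_k\in\mathcal S$ almost everywhere. By the form of $\nabla^2h(0)$, this mode
is almost everywhere related to both $e_j$ and $e_k$.

Finally, the $\psi_k$ cannot be divided into two nonempty groups with disjoint
supports. Indeed, each group has zero sum on its own support, so together they would
span a space of dimension at most $d-1$. Hence the modes just found are connected,
and Theorem \ref{exact} and Lemma \ref{lie} apply.
\end{proof}

\section{Conclusion}

We have determined the leading behaviour of the whole Lyapunov spectrum of a weakly
damped integrable Langevin system, under the hypotheses of Theorem \ref{exact}, and
shown that the same expression over the KAM tori bounds every gap from below in the
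non-integrable case. The conformal symplectic structure and the generating function
reduce the linearized flow to a diffusion on $\Sp$. Convergence in total variation
and the positivity of the entropy then make the estimate local in phase space.

For non-integrable systems we prove no upper bound, and chaotic regions may make the
exponents much larger than $\gamma^{1/3}$. The proofs give no rate of convergence in
\eqref{law}, and the friction threshold depends on the potential and on the
dimension.

\end{document}
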